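\documentclass[10pt]{amsart}

\usepackage{amsmath, amsfonts, amssymb, amsthm}

\numberwithin{equation}{section}

\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bG}{{\bf G}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\bB}{{\bf B}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Fbar}{\overline{\mathbb{F}}_q}
\newcommand{\Nm}{{\rm N}}

\begin{document}

\title[The Langlands group of a function field]{The Langlands group of a global function field \\ and \\ the Shafarevich property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
   We determine the Langlands group of a global function field $k$ up to isomorphism. It is a fiber product over the Weil group of extensions by compact simply connected groups, and every possible type, Galois action and extension class occurs countably infinitely often. Every embedding problem over $k$ with connected semisimple kernel has a Zariski dense $\ell$-adic solution. Over the algebraic closure of the field of constants the corresponding group is free, so that it depends neither on the curve nor on the characteristic. This extends the theorem of Harbater and Pop from finite groups to algebraic groups. The proof combines Poincar\'e series with the parameters of V.~Lafforgue and the Riemann Hypothesis.
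\end{abstract}

\maketitle

\section*{introduction}

Let $k$ be a global function field of characteristic $p$, with constants $\mathbb{F}_q$, absolute Galois group $\Gamma_k$ and Weil group $W_k$. Langlands predicted that the cuspidal automorphic representations of the general linear groups over a global field are parametrized by the irreducible representations of a single group \cite{langlands1979}. For $k$, such a group $L_k$ is obtained by Tannakian duality from the theorem of L.~Lafforgue \cite{llafforgue}. The construction does not say what the group is. In this article we determine it, as an extension of $W_k$.

The expected shape of the answer is due to Arthur \cite{arthur}. His candidate for the Langlands group is a fiber product over the Weil group of extensions by compact simply connected groups. In positive characteristic, Drinfeld has shown that the pro-semisimple completion of a fundamental group is independent of $\ell$ and has a simply connected identity component \cite{drinfeld}. This leaves open which simple factors occur, how the Galois group acts on them, which extension classes they carry, and with what multiplicities.

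These questions are a sharp form, over function fields, of Serre's inverse problem for motivic Galois groups \cite{serre}. Particular factors are known to occur. The Kloosterman sheaves of Heinloth, Ng\^o and Yun provide several, including exceptional ones \cite{hny}. Others come from lifting a given irreducible residual representation, as in the work of B\"ockle, Harris, Khare and Thorne \cite{bhkt} and of Fakhruddin, Khare and Patrikis \cite{fkp}. In order to identify $L_k$ one has to treat all Galois actions and all extension classes, without enlarging $k$ or its field of constants.

There is a companion problem over $k\Fbar$. Harbater \cite{harbater} and Pop \cite{pop} proved the function field case of the Shafarevich conjecture: the absolute Galois group of $k\Fbar$ is free. A counterpart for differential Galois groups is proved in \cite{bhhw}. We obtain the counterpart for local systems that are defined over a finite field.

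Call an algebraic group semisimple if its identity component is semisimple. Call an extension of $\Gamma_k$ by a non-trivial simply connected semisimple group \emph{elementary} if it permutes the simple factors transitively. Such an extension $\cE$ is given by a Galois action on a Dynkin diagram and a class in $H^2$ of the center, and its compact form pulls back to an extension $L_\cE$ of $W_k$ (see \S~1.3 and \S~4.1). Theorems~1.5, 4.2 and 4.4 give the following.

\subsection*{Theorem} \emph{Let $k$ be any global function field and let $\ell \neq p$.}
\begin{itemize}
   \item[(i)] (Structure). \emph{$L_k$ is isomorphic to the fiber product over $W_k$ of a countably infinite number of copies of each of the groups $L_\cE$.}
   \item[(ii)] (Embedding problems). \emph{Let $H \rightarrow H'$ be a surjection of semisimple groups over $\Ql$ with connected kernel. Every Zariski dense $\ell$-adic homomorphism $\Gamma_k \rightarrow H'$ lifts to a Zariski dense $\ell$-adic homomorphism $\Gamma_k \rightarrow H$.}
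   \item[(iii)] (Shafarevich property). \emph{The Tannakian group of those semisimple $\ell$-adic Galois representations of $k\Fbar$ which descend to some $k\mathbb{F}_{q^n}$ is the free pro-semisimple group of countable rank. Its isomorphism class does not depend on $k$ or on $p$.}
\end{itemize}

\medskip

The article is arranged as follows. In \S~1 we introduce the pro-semisimple completion $\cG_k$ of $\Gamma_k$ and list three axioms. Theorem~1.5 says that $\cG_k$ satisfies them and that they characterize it.

The existence part occupies \S~2. We realize a given extension inside the $L$-group of a quasi-split group, where the extension class becomes a central character. We then need a cusp form with this central character whose parameter, in the sense of V.~Lafforgue \cite{vlafforgue}, has the largest possible image. We construct a family of cusp forms by means of a Poincar\'e series, a method of globalization used by Henniart \cite{henniart} and, over function fields, by Gan and Lomel\'i \cite{ganlomeli}. The image is not forced by local conditions. We show instead that certain sums of Hecke eigenvalues over the places of degree $n$ are small in mean square, in a family whose level has degree $O(n)$. By the Riemann Hypothesis, such a sum is long enough to detect a pole of the corresponding $L$-function. The idea of recognizing a small image through poles is that of Langlands \cite{langlands2004}, and our test for a large image is a variant of Larsen's alternative \cite{katz}. No form of the Ramanujan conjecture is assumed for the quasi-split group.

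Uniqueness is proved in \S~3, where we also obtain the explicit form of the group. In \S~4 we pass to $L_k$, and we find the compact groups with semisimple identity component that are quotients of it. We then prove the Shafarevich property, together with a version for local systems that are not semisimple.

Our results concern $L_k$ as an extension of $W_k$. The isomorphism in (i) is not canonical and does not locate the Frobenius classes. Arthur's proposal also indexes the factors by automorphic representations of quasi-split groups. That is a statement of automorphy, and we do not prove it.

\section{Pro-semisimple groups}

We fix a prime $\ell \neq p$ and an isomorphism $\Ql \simeq \mathbb{C}$, by which we identify the two fields. Groups over $k$ are written in bold face. All other algebraic groups are linear algebraic groups over $\mathbb{C}$. The cardinality of the residue field at a place $v$ is denoted by $\Nm v$.

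\subsection{Group theoretic notation} We write $H^\circ$ for the identity component of $H$ and $\pi_0(H)$ for its group of components. As in \cite{drinfeld}, $H$ is called semisimple if $H^\circ$ is; finite groups are included. A pro-semisimple group is an affine group scheme over $\mathbb{C}$ all of whose algebraic quotients are semisimple. Profinite groups are viewed as pro-semisimple groups.

\subsection{Global notation} An $\ell$-adic homomorphism from a Galois group to an algebraic group is always understood to be continuous, defined over a finite extension of $\mathbb{Q}_\ell$, and unramified at almost all places. Let $\cC_k$ be the Tannakian category of $\ell$-adic representations of $\Gamma_k$ whose image has semisimple Zariski closure. Let $\cG_k$ be its Tannakian group. Then $\pi_0(\cG_k) = \Gamma_k$. For $H$ semisimple, surjections $\cG_k \rightarrow H$ are the same as Zariski dense $\ell$-adic homomorphisms $\Gamma_k \rightarrow H$.

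We use the following facts.
\begin{itemize}
   \item[(a)] Every irreducible $\ell$-adic representation of $\Gamma_k$ is the twist, by a character of ${\rm Gal}(\Fbar/\mathbb{F}_q)$, of one whose determinant has finite order. The objects of $\cC_k$ are the direct sums of irreducible representations with determinant of finite order (\S~1.3 of \cite{deligne}).
   \item[(b)] The irreducible objects of $\cC_k$ of dimension $n$ correspond to the cuspidal automorphic representations of ${\rm GL}_n(\mathbb{A}_k)$ with central character of finite order. Their Frobenius eigenvalues at unramified places have absolute value one (Th\'eor\`emes~VI.9 and VII.6 of \cite{llafforgue}).
   \item[(c)] The group $\Gamma_k$ has strict cohomological dimension $2$. Thus $H^3(\Gamma_k,X) = 0$ for every discrete module $X$ \cite{nsw}.
\end{itemize}

Let $k_1/k$ be finite and separable. Induction takes $\cC_{k_1}$ to $\cC_k$, so every object of $\cC_{k_1}$ is a summand of the restriction of an object of $\cC_k$. Hence $\cG_{k_1}$ is the inverse image of $\Gamma_{k_1}$ in $\cG_k$. In particular $\cG_{k_1}^\circ = \cG_k^\circ$.

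\subsection{Elementary extensions} Let $\Gamma$ be a profinite group and let $N$ be a connected semisimple algebraic group with center $Z$. An extension of $\Gamma$ by $N$ is a pro-semisimple group $\cE$ with $\cE^\circ = N$ and $\pi_0(\cE) = \Gamma$. Fix a pinning of $N$ and let $\cE_{\rm pin}$ be its stabilizer in $\cE$. Since $N/Z$ acts simply transitively on pinnings, $\cE_{\rm pin}$ is an extension of $\Gamma$ by $Z$, and
\begin{equation} \label{pinned}
   \cE = (N \rtimes \cE_{\rm pin})/Z.
\end{equation}
So $\cE$ is given by a continuous action of $\Gamma$ on $N$ preserving the pinning, together with a class
\begin{equation*}
   c(\cE) \in H^2(\Gamma,Z).
\end{equation*}
Any action and any class may be prescribed. Both are inflated from a finite quotient $\Delta$ of $\Gamma$, so that $\cE = E \times_\Delta \Gamma$ for an algebraic group $E$ with $E^\circ = N$ and $\pi_0(E) = \Delta$.

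We say that $\cE$ is elementary if $N$ is non-trivial and simply connected and $\Gamma$ permutes its simple factors transitively. Let $\mathfrak{e}(k)$ be the set of elementary extensions of $\Gamma_k$, up to isomorphism over $\Gamma_k$.

\subsection{Axioms for the pro-semisimple completion} Let $\cG$ be a pro-semisimple group with a given isomorphism $\pi_0(\cG) \simeq \Gamma_k$. We consider three properties.

\begin{itemize}
   \item[(i)] (Countability). \emph{$\cG$ is the inverse limit of a sequence of algebraic groups.}
   \item[(ii)] (Simple connectivity). \emph{$\cG^\circ$ is a product of simply connected almost simple groups.}
   \item[(iii)] (Lifting). \emph{Let $H \rightarrow H'$ be a surjection of semisimple algebraic groups with connected kernel. Then every surjection $\cG \rightarrow H'$ lifts to a surjection $\cG \rightarrow H$.}
\end{itemize}

\subsection{Theorem} \emph{The group $\cG_k$ has properties $(i)$--$(iii)$. Any group with these properties is isomorphic, over $\Gamma_k$, to the fiber product over $\Gamma_k$ of a countably infinite number of copies of each $\cE \in \mathfrak{e}(k)$.}

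\section{Existence}

The first two properties are known, and we recall the short proofs. The lifting property is deduced in \S~2.8 from Proposition~2.2, which is proved in \S\S~2.3--2.7.

\subsection{Countability and simple connectivity} There are countably many id\`ele class characters of finite order, and the cusp forms on ${\rm GL}_n$ with given level and central character span a space of finite dimension. By \S~1.2(b), the semisimple category $\cC_k$ has countably many simple objects. This is property~(i).

Property~(ii) is due to Drinfeld \cite{drinfeld}. Let $H$ be an algebraic quotient of $\cG_k$ and let $H^{\rm sc} \rightarrow H^\circ$ be the universal cover. Over a finite extension of $\mathbb{Q}_\ell$, this is a local isomorphism of $\ell$-adic Lie groups. So the restriction of $\Gamma_k \rightarrow H$ to some open subgroup $\Gamma_{k_1}$ lifts to a Zariski dense $\ell$-adic homomorphism into $H^{\rm sc}$. Since $\cG_{k_1}^\circ = \cG_k^\circ$, the map $\cG_k^\circ \rightarrow H^\circ$ factors through $H^{\rm sc}$. Hence $\cG_k^\circ$ is an inverse limit of simply connected semisimple groups under surjections. Each such surjection is the projection onto a direct factor, and property~(ii) follows.

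\subsection{Proposition} \emph{Let $\cE$ be an extension of $\Gamma_k$ by a simply connected semisimple group $N$, and let $H'$ be an algebraic quotient of $\cG_k$. There is a homomorphism $u: \cG_k \rightarrow \cE$ over $\Gamma_k$ such that the resulting map
\begin{equation*}
   \cG_k^\circ \rightarrow N \times H'^\circ
\end{equation*}
is surjective.}

\medskip

We may assume that $N$ is not trivial.

\subsection{Parameters of cusp forms} Let $\bG$ be a quasi-split connected reductive group over $k$, split by a finite Galois extension $k'$. Put $\Delta = {\rm Gal}(k'/k)$ and ${}^LG = \widehat{G} \rtimes \Delta$. We state what we need from Th\'eor\`eme~12.3 of V.~Lafforgue \cite{vlafforgue} and Th\'eor\`emes~0.1 and 8.1 of Genestier and Lafforgue \cite{gl}; see also the summary in \S~1 of \cite{ghs}.

\medskip

\noindent{\bf Theorem.} \emph{Let $\pi$ be a cuspidal automorphic representation of $\bG(\mathbb{A}_k)$ with central character of finite order. There is an $\ell$-adic homomorphism $\sigma_\pi: \Gamma_k \rightarrow {}^LG$ over $\Delta$, whose image has reductive Zariski closure, with the following properties.
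\begin{itemize}
   \item[(a)] At a place $v$ where $k'$ and $\pi$ are unramified, $\sigma_\pi$ is unramified and the semisimple part of $\sigma_\pi({\rm Frob}_v)$ is the Satake parameter of $\pi_v$.
   \item[(b)] At every place $v$, the semisimplification of the restriction of $\sigma_\pi$ to $W_{k_v}$ is the semisimple local parameter of $\pi_v$. The local parametrization is defined for all connected reductive groups over $k_v$. It is class field theory for tori, and it is compatible with normalized parabolic induction and with twisting by characters.
\end{itemize}
}

\medskip

We choose one such $\sigma_\pi$ for each $\pi$. Semisimplification does not change the restriction to wild inertia, so (b) has two consequences. First, suppose that $\pi_v$ has a non-zero vector fixed by a given compact open subgroup $J_v$. Then $\pi_v$ lies in one of finitely many Bernstein components, and the restriction of $\sigma_\pi$ to wild inertia at $v$ lies in a finite set of conjugacy classes that depends only on $J_v$. Second, suppose that $k'$ is unramified at $v$ and that $\pi_v$ has an Iwahori fixed vector. Then $\pi_v$ is a constituent of an unramified principal series, and $\sigma_\pi$ is tame at $v$.

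\subsection{From an extension to an $L$-group} Let $Z$ be the center of $N$. Choose a permutation $\Gamma_k$-lattice $P$ with an equivariant surjection $P \rightarrow Z$, and let $X$ be the kernel. Consider the tori $D = X \otimes \mathbb{C}^\times$ and $T = P \otimes \mathbb{C}^\times$. The isogeny $D \rightarrow T$ gives, on torsion points, an exact sequence
\begin{equation*}
   0 \rightarrow Z \rightarrow X \otimes \mathbb{Q}/\mathbb{Z} \rightarrow P \otimes \mathbb{Q}/\mathbb{Z} \rightarrow 0.
\end{equation*}
We have $H^2(\Gamma_k, X \otimes \mathbb{Q}/\mathbb{Z}) = H^3(\Gamma_k,X) = 0$ by \S~1.2(c). Thus $c(\cE)$ is the coboundary of a cocycle $\varphi: \Gamma_k \rightarrow T$ with finite image.

Let $\widehat{G}$ be the central product of $N$ and $D$ along $Z$. Its derived group is $N$, its center is $D$, and we have a map ${\rm ab}: \widehat{G} \rightarrow \widehat{G}/N = T$. The group $\Gamma_k$ acts on $\widehat{G}$ preserving a pinning. Choose a finite Galois extension $k'/k$, with group $\Delta$, such that this action and $\varphi$ factor through $\Delta$, and such that $\Gamma_{k'}$ maps into $H'^\circ$. Put
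\begin{equation} \label{insideL}
   E = \{ (g,\delta) \in \widehat{G} \rtimes \Delta \mid {\rm ab}(g) = \varphi(\delta) \}.
\end{equation}
The stabilizer of the pinning in $E$ consists of the pairs with $g \in D$. Its class is the coboundary of $\varphi$, and therefore $\cE \simeq E \times_\Delta \Gamma_k$.

Let $\bG$ be the quasi-split group over $k$ with ${}^LG = \widehat{G} \rtimes \Delta$. Since $N$ is simply connected, the center $\bZ$ of $\bG$ is the torus dual to $T$. It is a product of Weil restrictions of ${\rm GL}_1$. By Shapiro's lemma and class field theory, $\varphi$ corresponds to a character $\omega$ of $\bZ(k) \backslash \bZ(\mathbb{A}_k)$ of finite order.

Let $\pi$ be cuspidal with central character $\omega$. By \S~2.3(a), the cocycles ${\rm ab} \circ \sigma_\pi$ and $\varphi$ are cohomologous at almost all places. Under Shapiro's lemma their classes are tuples of Galois characters, so they are cohomologous by Chebotarev's theorem. After conjugation by an element of $\widehat{G}$ we may thus assume that
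\begin{equation*}
   \sigma_\pi(\Gamma_k) \subset E.
\end{equation*}

Let $S = \widehat{G}/D = N/Z$, and let $\tau_\pi: \Gamma_{k'} \rightarrow S$ be induced by $\sigma_\pi$. Let $M_\pi$ be the Zariski closure of the image of $\Gamma_{k'}$ in $S \times H'^\circ$. It is reductive and it surjects onto $H'^\circ$. If $M_\pi = S \times H'^\circ$, then $\sigma_\pi$ is Zariski dense in $E$ and defines the map $u$ of Proposition~2.2. It remains to find such a $\pi$.

\subsection{A test for large image} Write $S = \prod S_i$ as a product of simple groups, with Lie algebras $\mathfrak{s}_i$. By Jordan's theorem, the finite subgroups of $S_i$ have abelian subgroups of bounded index, so their irreducible representations have bounded dimension. Choose an irreducible representation $V_i$ of $S_i$ whose dimension exceeds this bound. With ${\rm End}^0$ denoting endomorphisms of trace zero and $\mathfrak{h}$ the Lie algebra of $H'$, put
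\begin{equation*}
   R = \bigoplus_i \left( \mathfrak{s}_i \oplus {\rm End}^0 \mathfrak{s}_i \oplus {\rm End}^0 V_i \right) \oplus \bigoplus_{i<j} \mathfrak{s}_i \otimes \mathfrak{s}_j, \qquad W = \mathbb{C} \oplus \mathfrak{h}.
\end{equation*}
The representation $R$ of $S$ is self-dual and has no non-zero invariants.

\medskip

\noindent{\bf Lemma.} \emph{Let $M \subset S \times H'^\circ$ be a closed reductive subgroup that surjects onto $H'^\circ$. If $(R \otimes W)^M = 0$, then $M = S \times H'^\circ$.}

\subsection*{Proof} The image $M_i$ of $M$ in $S_i$ is reductive, and it acts irreducibly on $\mathfrak{s}_i$ and on $V_i$ by Schur's lemma. It is not finite, by the choice of $V_i$. Its Lie algebra is a non-zero submodule of $\mathfrak{s}_i$, so $M_i = S_i$.

Each simple factor of ${\rm Lie}(S) \oplus \mathfrak{h}$ is now the quotient of ${\rm Lie}(M)$ by a maximal ideal. The ideals belonging to the factors of $\mathfrak{h}$ are distinct. Suppose that the ideal belonging to some $\mathfrak{s}_i$ belongs to another factor as well. Then the two factors are isomorphic self-dual $M$-modules, and their tensor product has an invariant vector. This tensor product is contained in $R \otimes W$, a contradiction. So all the ideals are distinct, and ${\rm Lie}(M) = {\rm Lie}(S) \oplus \mathfrak{h}$. \qed

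\subsection{A family of cusp forms} Let $\bG_{\rm ad} = \bG/\bZ$. By Hilbert's Theorem~90, the map $\bG \rightarrow \bG_{\rm ad}$ is surjective on points over $k$, over $k_v$ and over $\mathbb{A}_k$. Since $\bG_{\rm ad}(k)$ is Zariski dense, there are Borel subgroups $\bB_1, \ldots, \bB_r$ of $\bG_{\rm ad}$, defined over $k$, such that
\begin{equation} \label{borels}
   \bB_1(k) \cap \cdots \cap \bB_r(k) = \{ 1 \}.
\end{equation}
Fix a closed embedding of $\bG_{\rm ad}$ into a special linear group. For each $i$, fix finitely many polynomials in the matrix entries that define $\bB_i$.

Choose a finite set $\Sigma$ of places of $k$, containing a place $v_0$ that splits completely in $k'$. We take $\Sigma$ so large that, away from it, $k'$, $\omega$ and $W$ are unramified, the groups above extend to reductive and Borel group schemes, and the embedding and the polynomials are integral.

Let $Q$ be the cardinality of the field of constants of $k'$, and let $d = \dim (R \otimes W)$. Let $\cY_m$ be the set of places $y$ of $k'$ with $\Nm y = Q^m$ that lie above a place $x \notin \Sigma$ which splits completely in $k'$. It has $O(Q^m)$ elements, and it is not empty for large $m$. For a representation $U$ of $S$ we write
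\begin{equation*}
   t_\pi(y,U) = {\rm tr}(\tau_\pi({\rm Frob}_y) \mid U), \qquad
   A_\pi(m) = \sum_{y \in \cY_m} t_\pi(y,R) \, {\rm tr}({\rm Frob}_y \mid W).
\end{equation*}
All the representations we use are self-dual, so the choice between arithmetic and geometric Frobenius plays no role. By \S~1.2(b), we have $\left| {\rm tr}({\rm Frob}_y \mid W) \right| \leq \dim W$. From here on $n$ is a large integer. Implied constants do not depend on $n$, $m$, $y$ or $\pi$.

\medskip

\noindent{\bf Lemma.} \emph{There are an integer $b > d$ and compact open subgroups $J_v \subset \bG(k_v)$, $v \in \Sigma$, with the following property. For every large $n$ there exist places $v_1, \ldots, v_r \notin \Sigma$ with $\Nm v_i = Q^{bn}$, a finite set $\mathfrak{F}_n$ of cuspidal automorphic representations of $\bG(\mathbb{A}_k)$ with central character $\omega$, and positive weights $w(\pi)$ of sum one, such that:
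\begin{itemize}
   \item[(a)] each $\pi \in \mathfrak{F}_n$ has a $J_v$-fixed vector at $v \in \Sigma$, has an Iwahori fixed vector at each $v_i$, and is unramified elsewhere;
   \item[(b)] $\sum_\pi w(\pi) \left| t_\pi(y,\wedge^j R) \right|^2 \ll 1$ for $y \in \cY_n$ and all $j$;
   \item[(c)] $\sum_\pi w(\pi) \left| A_\pi(m) \right|^2 \ll Q^m$ for $m \leq dn$.
\end{itemize}
}

\subsection*{Proof} We define a function $e = \otimes \, e_v$ on $\bG(\mathbb{A}_k)$ that transforms under the center by $\omega$. At $v_0$ the group is split and $\omega_{v_0}$ is trivial. Let $e_{v_0}$ be a non-zero matrix coefficient of a supercuspidal representation of $\bG_{\rm ad}(k_{v_0})$, and choose $J_{v_0}$ so that $e_{v_0}$ is right $J_{v_0}$-invariant. At the other places of $\Sigma$, choose $J_v$ so that $\omega_v$ is trivial on $J_v \cap \bZ(k_v)$. Take distinct places $v_i$ of norm $Q^{bn}$, where $b$ is fixed below, and let $J_{v_i} \subset \bG(\cO_{v_i})$ be the Iwahori subgroup defined by the reduction of $\bB_i$. At all remaining places let $J_v = \bG(\cO_v)$. For $v \neq v_0$, let $e_v$ be supported on $\bZ(k_v)J_v$, with $e_v(zj) = \omega_v(z)$. We normalize the Haar measures on the groups $\bG_{\rm ad}(k_v)$ so that each $e_v$ has $L^2$-norm one.

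For a smooth function $f$ with central character $\omega$ and compact support modulo the center, consider the Poincar\'e series
\begin{equation*}
   P_f(g) = \sum_{\gamma \in \bZ(k) \backslash \bG(k)} f(\gamma g).
\end{equation*}
The constant terms of $P_e$ vanish, because the integrals of $e_{v_0}$ along cosets of unipotent radicals of proper parabolic subgroups vanish. So $P_e$ is a cusp form, invariant under $\prod J_v$. Write it as a finite orthogonal sum of non-zero isotypic components $P_\pi$. This defines $\mathfrak{F}_n$, and we put $w(\pi) = \| P_\pi \|^2$. Property~(a) is clear.

Let $y \in \cY_m$ with $m \leq dn$, and let $x$ be the place below $y$. It is not one of the $v_i$, since $b > d$. The group $\bG$ is split over $k_x = k'_y$. For $U = \wedge^j R$, let $h_{y,U}$ be the element of the spherical Hecke algebra of $\bG(k_x)$ whose Satake transform is the character of $U$. It acts on $P_\pi$ by $t_\pi(y,U)$.

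We claim that, for a suitable $b$ and all large $n$,
\begin{equation} \label{isometry}
   \| P_f \| = \| f \|
\end{equation}
for every $f$ in the span of $e$ and the functions $h_{y,U} e$. It is enough to show that if $\gamma \in \bG_{\rm ad}(k)$ carries a point in the support of one of these functions to a point in the support of a second one, possibly the same, then $\gamma = 1$. Let $F$ be one of the polynomials defining $\bB_i$. The support of $h_{y,U}$ consists of double cosets of cocharacters that are weights of $U$. Hence there is a constant $C$, independent of $b$ and $n$, with the following property. We have $|F(\gamma)|_v \leq C$ for $v \in \Sigma$. We have $|F(\gamma)|_x \leq (\Nm x)^C$ at the places, at most two, where a Hecke operator is applied. We have $|F(\gamma)|_{v_i} \leq Q^{-bn}$, since $\gamma$ reduces to an element of $\bB_i$ there. At all other places $|F(\gamma)|_v \leq 1$. Therefore
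\begin{equation*}
   \prod_v |F(\gamma)|_v \leq C^{|\Sigma|} \, Q^{2Cdn - bn}.
\end{equation*}
Fix $b > \max(d,2Cd)$. For large $n$ the product formula gives $F(\gamma) = 0$. So $\gamma$ lies in every $\bB_i(k)$, and $\gamma = 1$ by \eqref{borels}. This proves \eqref{isometry}. In particular the weights have sum one, and
\begin{equation} \label{meansquare}
   \sum_\pi w(\pi) \Big| \sum_y a_y t_\pi(y,U) \Big|^2 = \Big\| \sum_y a_y h_{y,U} e \Big\|^2
\end{equation}
for any complex numbers $a_y$, $y \in \cY_m$.

We now estimate the right hand side. Since $U$ is trivial on the center of $\widehat{G}$, the support of $h_{y,U}$ lies in the group $\bG_{\rm der}(k_x) \bG(\cO_x)$. This group meets $\bZ(k_x)\bG(\cO_x)$ in $\bG(\cO_x)$. So the inner products below can be computed in the spherical Hecke algebra, where they are given by the Plancherel measure $\mu_x$:
\begin{equation*}
   \langle h_{y,U} e_x, e_x \rangle = \int {\rm tr}\, U \, d\mu_x, \qquad
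   \| h_{y,U} e_x \|^2 = \int \left| {\rm tr}\, U \right|^2 d\mu_x \leq (\dim U)^2.
\end{equation*}
This gives (b). By Macdonald's formula \cite{macdonald}, $\mu_x$ has density $1 + O(\Nm x^{-1})$ with respect to the image of the Haar measure of a maximal compact subgroup of $\widehat{G}$. Since $R$ has no invariants, it follows that $\langle h_{y,R} e_x, e_x \rangle \ll Q^{-m}$. Thus $\langle h_{y,R} e, h_{y',R} e \rangle$ is $O(Q^{-2m})$ if $y$ and $y'$ lie above different places of $k$. It is $O(1)$ for the remaining $O(Q^m)$ pairs. Now (c) follows from \eqref{meansquare}. \qed

\subsection{The Riemann Hypothesis} We complete the proof of Proposition~2.2. Let $\pi \in \mathfrak{F}_n$. By \S~1.2(a) and (b), applied to $k'$, every irreducible constituent of $R \circ \tau_\pi$ is pure of some real weight with respect to our identification $\Ql \simeq \mathbb{C}$. So there is a real number $\theta_\pi$ such that, at every unramified place $y$, the largest absolute value of an eigenvalue of ${\rm Frob}_y$ on $R \circ \tau_\pi$ is $(\Nm y)^{\theta_\pi}$. Take one $y \in \cY_n$. Bounding the roots of a polynomial by its coefficients, we get
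\begin{equation*}
   Q^{n\theta_\pi} \leq \sum_{j \geq 0} \left| t_\pi(y,\wedge^j R) \right|.
\end{equation*}
By part~(b) of the lemma of \S~2.6, the representations with $\theta_\pi > 1/8$ have total weight $O(Q^{-n/4})$. By part~(c), those with $|A_\pi(m)| > Q^{5m/8}$ have total weight $O(Q^{-m/4})$. Hence, for large $n$, there is a $\pi \in \mathfrak{F}_n$ such that
\begin{equation} \label{goodpi}
   \theta_\pi \leq 1/8, \qquad |A_\pi(m)| \leq Q^{5m/8} \quad \text{for } m = n, 2n, \ldots, dn.
\end{equation}

Let $Y$ be the affine curve over $\mathbb{F}_Q$ obtained from the projective curve of $k'$ by removing the places above $\Sigma \cup \{ v_1, \ldots, v_r \}$. The representation $(R \circ \tau_\pi) \otimes W$ defines a semisimple lisse sheaf $\mathcal{F}$ of rank $d$ on $Y$. Write $H^i_c$ for its compactly supported cohomology over $\Fbar$. We have $H^0_c = 0$. The group $H^2_c$ is the space of geometric coinvariants, twisted by $-1$, and has dimension at most $d$. We have removed $O(n)$ geometric points. By \S~2.3, the Swan conductors of $\mathcal{F}$ are bounded independently of $n$ above $\Sigma$, and they vanish above the $v_i$. The Grothendieck-Ogg-Shafarevich formula therefore gives
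\begin{equation*}
   \dim H^1_c \ll n.
\end{equation*}
By \eqref{goodpi} and Deligne's theorem (\S~3.3 of \cite{deligne}), the Frobenius eigenvalues on $H^1_c$ have absolute value at most $Q^{5/8}$.

Let $m$ be one of $n, 2n, \ldots, dn$. A point of $Y(\mathbb{F}_{Q^m})$ that does not lie over an element of $\cY_m$ lies over a place of $k$ of norm at most $Q^{m/2}$. There are $O(mQ^{m/2})$ such points, and the trace of Frobenius at each of them is $O(Q^{m/8})$. The remaining points contribute $mA_\pi(m)$ to the trace formula. If $\beta_1, \ldots, \beta_s$ are the Frobenius eigenvalues on $H^2_c$, we conclude that
\begin{equation*}
   \sum_{j=1}^s (\beta_j/Q)^m \ll n \, Q^{-3m/8}, \qquad m = n, 2n, \ldots, dn.
\end{equation*}
These are the first $d$ power sums of the $s \leq d$ numbers $(\beta_j/Q)^n$. By Newton's identities, the elementary symmetric functions of these numbers tend to zero as $n$ grows. So for large $n$ no $\beta_j$ is equal to $Q$.

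A non-zero $\Gamma_{k'}$-invariant vector would give a constant direct summand of $\mathcal{F}$, and hence the eigenvalue $Q$ on $H^2_c$. Therefore $(R \otimes W)^{M_\pi} = 0$. The lemma of \S~2.5 gives $M_\pi = S \times H'^\circ$, which proves Proposition~2.2. \qed

\subsection{The lifting property} We begin with a construction that will be used again in \S~4. Let $\cG$ be a pro-semisimple group with property~(ii), and put $\Gamma = \pi_0(\cG)$. Let $H \rightarrow H'$ be a surjection of semisimple algebraic groups, with kernel $N_0$ not necessarily connected. Let $\rho: \cG \rightarrow H'$ be surjective.

Let $N_1$ be the product of the almost simple factors of $H^\circ$ that are not in $N_0$. It is normal in $H$, and $N_1 \rightarrow H'^\circ$ is an isogeny. By property~(ii), $\cG^\circ \rightarrow H'^\circ$ has a unique lift $\rho_1: \cG^\circ \rightarrow N_1$. By uniqueness, the graph of $\rho_1$ is normal in $H \times_{H'} \cG$. Let $\cE_0$ be the quotient. It surjects onto $\Gamma$ with kernel $N_0$, and the natural map
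\begin{equation} \label{splitoff}
   H \times_{H'} \cG \rightarrow \cE_0 \times_\Gamma \cG
\end{equation}
is an isomorphism, as both sides are extensions of $\cG$ by $N_0$. So any homomorphism $u: \cG \rightarrow \cE_0$ over $\Gamma$ defines a lift $\rho_u: \cG \rightarrow H$ of $\rho$. For $g \in \cG^\circ$ we have $\rho_u(g) = u(g)\rho_1(g)$. Consequently,
\begin{equation} \label{criterion}
   \rho_u(\cG^\circ) = H^\circ \quad \text{whenever} \quad (u,\rho): \cG^\circ \rightarrow N_0^\circ \times H'^\circ \ \text{is surjective}.
\end{equation}

Now take $\cG = \cG_k$ and $N_0$ connected, with universal cover $N$. Let $Z$ and $Z_0$ be the centers of $N$ and $N_0$. The map $H^2(\Gamma_k,Z) \rightarrow H^2(\Gamma_k,Z_0)$ is surjective by \S~1.2(c). By \S~1.3, $\cE_0$ is then a quotient of an extension $\cE$ of $\Gamma_k$ by $N$. Compose the map of Proposition~2.2 with $\cE \rightarrow \cE_0$. The resulting lift of $\rho$ contains $H^\circ$ in its image, by \eqref{criterion}. It is surjective, since $\pi_0(H) = \pi_0(H')$. This is property~(iii), and the first assertion of Theorem~1.5 is proved.

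\section{Uniqueness}

In this section $\cG$ is any pro-semisimple group with $\pi_0(\cG) = \Gamma_k$ that has properties (i)--(iii).

\subsection{Decomposition into elementary extensions} Write $\cG^\circ = \prod_{i \in I} N_i$, with each $N_i$ simply connected and almost simple. The set $I$ is countable by property~(i). Conjugation gives an action of $\Gamma_k$ on $I$. The indices for which $N_i$ has non-trivial image in a given algebraic quotient of $\cG$ form a finite stable set, so all orbits are finite. For an orbit $O$, the group
\begin{equation*}
   \cG_O = \cG \Big/ \prod_{i \notin O} N_i
\end{equation*}
is an elementary extension of $\Gamma_k$. The map from $\cG$ to the fiber product of the $\cG_O$ over $\Gamma_k$ is an isomorphism on identity components and on groups of components. Hence it is an isomorphism.

\subsection{Multiplicities} It remains to see that each $\cE \in \mathfrak{e}(k)$ is isomorphic to $\cG_O$ for infinitely many orbits $O$. Write $\cE = E \times_\Delta \Gamma_k$ with $E^\circ = N$, as in \S~1.3. Let $O_1, \ldots, O_s$ be any orbits. Choose an algebraic quotient $H'$ of $\cG$ through which $\cG \rightarrow \Delta$ factors, and in which every $N_i$ with $i \in O_1 \cup \cdots \cup O_s$ has non-trivial image.

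Apply property~(iii) to $E \times_\Delta H' \rightarrow H'$, whose kernel is $N$. We obtain a homomorphism $\cG \rightarrow \cE$ over $\Gamma_k$ such that $\cG^\circ \rightarrow N \times H'^\circ$ is surjective. Under the latter map, each $N_i$ goes either to the identity or onto an almost simple factor. Let $O$ be the set of $i$ for which $N_i$ goes onto a factor of $N$. It is disjoint from $O_1, \ldots, O_s$. The map $\prod_{i \in O} N_i \rightarrow N$ is an isogeny, hence an isomorphism. Since $\cE$ is elementary, $O$ is a single orbit, and $\cG_O \simeq \cE$. This completes the proof of Theorem~1.5. \qed

\section{The Langlands group and the Shafarevich property}

\subsection{The Langlands group} Let $\cG_k^{\rm c}$ be a compact form of $\cG_k$, that is, the inverse limit of compatible maximal compact subgroups of its algebraic quotients. The Langlands group of $k$ is the locally compact group
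\begin{equation*}
   L_k = \cG_k^{\rm c} \times_{\Gamma_k} W_k.
\end{equation*}
As for the Weil group itself, its irreducible continuous representations of finite dimension are the twists of those of $\cG_k^{\rm c}$ by characters of the quotient $\mathbb{Z}$ of $W_k$. By \S~1.2(b), those of dimension $n$ correspond to the cuspidal automorphic representations of ${\rm GL}_n(\mathbb{A}_k)$.

Let $\cE \in \mathfrak{e}(k)$ be written as in \eqref{pinned}. The pinning determines a compact form $N^{\rm c}$ of $N$, which is stable under $\cE_{\rm pin}$. We put
\begin{equation*}
   \cE^{\rm c} = (N^{\rm c} \rtimes \cE_{\rm pin})/Z, \qquad L_\cE = \cE^{\rm c} \times_{\Gamma_k} W_k.
\end{equation*}

\subsection{Theorem} \emph{The Langlands group has the following properties.}
\begin{itemize}
   \item[(i)] (Structure). \emph{$L_k$ is isomorphic, over $W_k$, to the fiber product over $W_k$ of a countably infinite number of copies of each $L_\cE$, $\cE \in \mathfrak{e}(k)$.}
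   \item[(ii)] (Inverse problem). \emph{A compact Lie group with semisimple identity component is a quotient of $L_k$ if and only if its group of components is a Galois group over $k$. The Galois extension may be prescribed.}
\end{itemize}

\subsection*{Proof} By Theorem~1.5, the fiber product of the groups $\cE^{\rm c}$, each taken countably infinitely often, is a compact form of $\cG_k$. Compact forms are unique up to conjugacy, so this gives (i). The condition in (ii) is necessary because $W_k$ and $\Gamma_k$ have the same finite quotients. Conversely, let $H$ be the complexification of the compact group. Apply the lifting property to $H \rightarrow \pi_0(H)$ and to the given surjection $\Gamma_k \rightarrow \pi_0(H)$. Then $\cG_k^{\rm c}$ maps onto a maximal compact subgroup of $H$. So does $L_k$, since it contains the identity component of $\cG_k^{\rm c}$ and surjects onto $\pi_0(H)$. \qed

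\subsection{The geometric groups} Let $\overline{\Gamma} \subset \Gamma_k$ be the absolute Galois group of $k\Fbar$, and let $\cG_k^{\rm geo}$ be its inverse image in $\cG_k$. Since $\Gamma_k/\overline{\Gamma}$ is abelian, the Zariski closure of $\overline{\Gamma}$ in a semisimple quotient of $\cG_k$ contains the identity component. So $\cG_k^{\rm geo}$ is the Zariski closure of $\overline{\Gamma}$ in $\cG_k$. By \S~1.2, it is the Tannakian group of the semisimple $\ell$-adic representations of $\overline{\Gamma}$ that extend to the Galois group of some $k\mathbb{F}_{q^n}$.

Let $\cG_k^{\rm mix}$ be the Tannakian group of all $\ell$-adic representations of $\overline{\Gamma}$ whose semisimplification is of this kind. A category of this sort, on a fixed variety, is considered in \cite{glr}. The maximal pro-reductive quotient of $\cG_k^{\rm mix}$ is $\cG_k^{\rm geo}$. Hence the solvable radical of every algebraic quotient of $\cG_k^{\rm mix}$ is unipotent.

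Let $\mathfrak{C}$ be either the class of semisimple groups or the class of algebraic groups whose solvable radical is unipotent. We call a group $\cG$ \emph{free pro-$\mathfrak{C}$ of countable rank} if it is the inverse limit of a sequence of surjections in $\mathfrak{C}$, and if for every surjection $H \rightarrow H'$ in $\mathfrak{C}$, every surjection $\cG \rightarrow H'$ lifts to a surjection $\cG \rightarrow H$. For the class of finite groups, this is Iwasawa's characterization of the free profinite group of countable rank \cite{iwasawa}.

Iwasawa's argument shows that two such groups $\cG$ and $\cG'$ are isomorphic. Given a common quotient $H'$, any larger algebraic quotient of $\cG$ can be made into a common quotient over $H'$, by the lifting property of $\cG'$. The same holds with the two groups exchanged. Alternating these steps exhausts both groups.

\subsection{Theorem} \emph{Let $k$ be any global function field.}
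\begin{itemize}
   \item[(i)] (Semisimple case). \emph{$\cG_k^{\rm geo}$ is free pro-semisimple of countable rank.}
   \item[(ii)] (Mixed case). \emph{$\cG_k^{\rm mix}$ is free of countable rank for the class of groups whose solvable radical is unipotent.}
\end{itemize}
\emph{In particular, as groups over $\mathbb{C}$, neither depends on $k$, $p$ or $\ell$, up to isomorphism.}

\subsection*{Proof} The group $\cG_k^{\rm geo}$ inherits countability and simple connectivity from $\cG_k$. Let $H \rightarrow H'$ be a surjection of semisimple groups with kernel $N_0$, and let $\rho: \cG_k^{\rm geo} \rightarrow H'$ be surjective. Form the group $\cE_0$ of \S~2.8. The profinite group $\pi_0(\cE_0)$ is an extension of $\overline{\Gamma}$ by the finite group $\pi_0(N_0)$. By \eqref{splitoff} it surjects onto $\pi_0(H)$.

Choose an open normal subgroup $V$ of $\pi_0(\cE_0)$ that meets $\pi_0(N_0)$ trivially and has trivial image in $\pi_0(H)$. We may view $V$ as a subgroup of $\overline{\Gamma}$. By the theorem of Harbater and Pop \cite{harbater, pop}, $\overline{\Gamma}$ is free profinite of countably infinite rank. So $\overline{\Gamma} \rightarrow \overline{\Gamma}/V$ lifts to a surjection $\overline{\Gamma} \rightarrow \pi_0(\cE_0)/V$. This lift defines a section $s: \overline{\Gamma} \rightarrow \pi_0(\cE_0)$ whose image surjects onto $\pi_0(H)$.

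The inverse image of $s(\overline{\Gamma})$ in $\cE_0$ is an extension of $\overline{\Gamma}$ by $N_0^\circ$. Its class vanishes, because $\overline{\Gamma}$ is free. It is therefore $N_0^\circ \rtimes \overline{\Gamma}$, for an action preserving a pinning. This action has finite image, so it extends to $\Gamma_{k_1}$ for some $k_1 = k\mathbb{F}_{q^n}$. Let $N$ be the universal cover of $N_0^\circ$. Apply Proposition~2.2 over $k_1$ to $N \rtimes \Gamma_{k_1}$ and to an algebraic quotient of $\cG_{k_1}$ through whose identity component $\cG_k^\circ \rightarrow H'^\circ$ factors. By restriction we obtain a homomorphism $u: \cG_k^{\rm geo} \rightarrow \cE_0$ over $\overline{\Gamma}$. The image of $\rho_u$ contains $H^\circ$ by \eqref{criterion}, and it surjects onto $\pi_0(H)$ by the choice of $s$. This proves (i).

We turn to (ii). Let $Y$ run over the non-empty affine open subsets of the curve of $k\Fbar$. For a non-zero representation $U$ of $\cG_k^{\rm mix}$, the space $H^1(\cG_k^{\rm mix},U)$ is the increasing union of the spaces $H^1(\pi_1(Y),U)$, over those $Y$ on which $U$ is unramified. These have finite dimension, and the dimension is unbounded by the Euler characteristic formula. So $H^1(\cG_k^{\rm mix},U)$ has countably infinite dimension. There are countably many simple objects, so each step in the socle filtration of the coordinate ring of $\cG_k^{\rm mix}$ has countable dimension. Hence $\cG_k^{\rm mix}$ is the limit of a sequence of algebraic groups.

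A surjection $H \rightarrow H'$ in our class is a composite of surjections whose kernel is either reductive, or a vector group on which the quotient acts irreducibly. We may treat these two cases separately.

Suppose that the kernel is reductive. Then $H$ and $H'$ have isomorphic unipotent radicals, and $H = H' \times_{H'_{\rm red}} H_{\rm red}$, where the subscript denotes the quotient by the unipotent radical. Part~(i) gives a surjective lift to $H_{\rm red}$, and hence a lift to $H$. Its image $M$ surjects onto $H'$ and onto $H_{\rm red}$. So the unipotent radical of $M$ surjects onto that of $H'$, and $M_{\rm red}$ surjects onto $H_{\rm red}$. Comparing dimensions and components, we find $M = H$.

Suppose that the kernel is an irreducible representation $U$ of $H'$. The given map to $H'$ comes from an $\ell$-adic homomorphism of some $\pi_1(Y)$. The morphism $H \rightarrow H'$ has a section as a morphism of varieties, so the obstruction to lifting lies in the continuous cohomology group $H^2(\pi_1(Y),U)$. This group is zero, as $Y$ is an affine curve over $\Fbar$. Any lift factors through $\cG_k^{\rm mix}$, because $H_{\rm red} = H'_{\rm red}$. If a lift is not surjective, its image meets $U$ trivially, and then $H = U \rtimes H'$. In that case the lifts correspond to cocycles with values in $U$, and a lift is surjective unless its cocycle is inflated from an algebraic cocycle of $H'$. The space $H^1(H',U)$ has finite dimension and $H^1(\cG_k^{\rm mix},U)$ does not. So a surjective lift exists, and (ii) follows. The last assertion is the uniqueness noted in \S~4.3. \qed

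\end{document}
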